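\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\kk{\mathbf{k}}
\def\PP{\mathbb{P}}
\def\vol{{\sf{vol}}}
\def\ord{{\sf{ord}}}
\def\mult{{\sf{mult}}}
\numberwithin{equation}{section}

\begin{document}

\title[Degree growth in dimension three]{Degree growth of birational transformations of projective threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a birational transformation of a complex projective threefold, with dynamical degree $\lambda>1$. We prove that the degree of $f^n$ is comparable to $n^\ell\lambda^n$ for an integer $\ell$, and that $\ell=0$ when the threefold is uniruled. In particular, Silverman's conjecture on degree growth holds for all Cremona transformations of $\PP^3$ with $\lambda>1$. In every dimension, we also exclude polynomial factors for sufficiently ramified maps of uniruled varieties that preserve no fibration.
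\end{abstract}

\maketitle

\section{Introduction}

The degrees of the iterates of a rational map $f\colon X\dashrightarrow X$ grow at an exponential rate $\lambda(f)$, the dynamical degree of $f$. For a birational transformation of a surface with $\lambda(f)>1$, this number determines the order of growth: the ratio $\deg(f^n)/\lambda(f)^n$ stays between two positive constants. Our goal is to prove the same statement for birational transformations of $\PP^3$. All varieties are defined over $\C$ unless otherwise specified.

\subsection{Dynamical degrees and polynomial factors}

\subsubsection{Dynamical degrees}
Let $X$ be a smooth projective variety of dimension $d$, let $H$ be a very ample divisor on $X$, and let $f$ be a dominant rational self-map of $X$. The $p$-th degree of $f$ is $\deg_p(f)=(f^*H)^p\cdot H^{d-p}$, the intersection being computed on the graph of $f$. The {\bf dynamical degrees} are the limits
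\[
\lambda_p(f)=\lim_{n\to+\infty}\deg_p(f^n)^{1/n}.
\]
We set $\deg=\deg_1$ and $\lambda=\lambda_1$, and we write $u_n\asymp v_n$ when $u_n/v_n$ stays between two positive constants. The order of growth of $\deg(f^n)$ is unchanged if $X$ is replaced by a birational model and $H$ by a big and nef divisor; the ratio $\deg(f^n)/\lambda(f)^n$ is bounded away from $0$; and $\lambda_2(f)\leq\lambda_1(f)^2$ (see \cite{DS,Dang}). The map $f$ is {\bf resonant} if $\lambda_2(f)=\lambda_1(f)^2$.

\subsubsection{Silverman's conjecture}
For $X=\PP^d$, Silverman conjectured that
\[
\ell(f)=\inf\{\ell\geq 0\;\vert\;\deg(f^n)=O(n^\ell\lambda(f)^n)\}
\]
is an integer between $0$ and $d$ (see \cite[Conjecture~2]{Sil}). The upper bound fails for a transformation of $\PP^3$ with $\lambda=1$ and $\ell=4$ (see \cite{Urech}). The integrality of $\ell(f)$ is open.

\begin{eg}\label{eg:jordan}
The map $(x,y)\mapsto(x^2,xy^2)$ satisfies $\deg(f^n)\asymp n2^n$. If $A\in{\sf SL}_2(\Z)$ has spectral radius $\lambda>1$, the monomial transformation of $\PP^4$ with matrix $\left(\begin{smallmatrix}A&I\\0&A\end{smallmatrix}\right)$ is birational and satisfies $\deg(f^n)\asymp n\lambda^n$. Both maps preserve a fibration.
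\end{eg}

\subsubsection{Known results}
The conjecture was proved by Diller and Favre for birational transformations of surfaces \cite{DiF}, and by Favre and Jonsson for polynomial maps of $\C^2$ \cite{FJ}. Integrality is a matter of linear algebra for monomial maps and for algebraically stable maps. The non-resonant case is settled by the next theorem, which is due to Boucksom, Favre and Jonsson when $d=2$ (see \cite{BFJ,DF}).

\begin{thm}[Dang and Favre]\label{thm:DF}
If $\lambda_2(f)<\lambda_1(f)^2$, then $\deg(f^n)/\lambda(f)^n$ converges to a positive real number.
\end{thm}

Its proof rests on a spectral gap, which disappears in the resonant case. There, the best general estimate is a recent theorem of Hu \cite{Hu}: it gives $\ell(f)\leq 2d-2$ for all maps, and $\ell(f)\leq 2$ for birational transformations of threefolds with $\lambda(f)>1$. It does not decide whether $\ell(f)$ is an integer.

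\subsection{Threefolds}

\begin{thmA}
Let $f$ be a birational transformation of a smooth projective threefold $X$, with $\lambda(f)>1$.
\begin{enumerate}
\item If $X$ is uniruled, for instance if $X=\PP^3$, then $\deg(f^n)\asymp\lambda(f)^n$.
\item In all cases, there is an integer $\ell\geq 0$ such that $\deg(f^n)\asymp n^\ell\lambda(f)^n$.
\end{enumerate}
\end{thmA}

By the Lefschetz principle, this holds over every field of characteristic $0$. Example~\ref{eg:jordan} shows that Assertion~(1) extends neither to non-invertible maps nor to dimension $4$.

\begin{eg}
The transformation $f(x,y,z)=(y,z,x+y^2)$ is resonant, with $\lambda_1=\sqrt2$ and $\lambda_2=2$. Its degrees are $\deg(f^n)=2^{\lceil n/2\rceil}$, so that $\deg(f^n)/\lambda(f)^n$ does not converge. The monomial transformation $(y/x,z/x,x)$ is resonant too, and its degrees satisfy no linear recurrence (see \cite{HP}).
\end{eg}

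\begin{rem}
We do not treat the case $\lambda(f)=1$, and we do not know whether $\ell>0$ occurs in Assertion~(2).
\end{rem}

\subsection{Ramified maps in arbitrary dimension}
The map $f$ is {\bf primitive} if there is no dominant rational map $\pi\colon X\dashrightarrow Z$, with $0<\dim Z<d$, such that $\pi\circ f=g\circ\pi$ for a rational self-map $g$ of $Z$. A prime divisor $E$ on a birational model of $X$ is {\bf critical} if the valuation $\ord_E$ is ramified over the subfield $(f^k)^*\C(X)$ for some $k\geq1$.

\begin{thmB}
Let $f$ be a primitive dominant rational self-map of a uniruled variety $X$. Assume that there are critical divisors $E_1,\dots,E_r$, smooth and disjoint on some smooth model $Y$ of $X$, such that $K_Y+E_1+\dots+E_r$ has positive Iitaka dimension. Then $\deg(f^n)\asymp\lambda(f)^n$.
\end{thmB}

On $\PP^d$, the assumption on critical divisors is satisfied as soon as the Jacobian hypersurface of some iterate $f^k$ has a component of degree at least $d+2$, with canonical singularities, which is not contracted by $f^k$. For such maps, {\sl an unbounded factor in front of $\lambda(f)^n$ forces an invariant fibration}.

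\subsection{Strategy}
For every $\rho>\lambda(f)$, there is a big and nef real class $L$ with $f^*L\leq\rho L$. We try to replace it by an integral polarization of bounded volume. This gives conjugates of $f$ which lie in a bounded family and satisfy $\deg(f^n)\leq C\rho^n$, with $C$ independent of $\rho$. Since the family is Noetherian, one of them satisfies $\deg(f^n)\leq C\lambda(f)^n$. The technique of combining a degree bound in the conjugacy class with Xie's semicontinuity \cite{Xie15} and Noetherianity is due to Blanc and Cantat \cite{BC}, who use it to show that the dynamical degrees of birational surface maps are well ordered.

The difficulty is to pass from real classes to integral ones. As for the plane blown up at nine points, $L$ may be close to an anticanonical class which is nef but not big. In dimension $3$ we show that one can still find a non-zero integral nef class; resonance then implies that the sum of this class and two of its iterates is big.

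\subsection{Organization of the paper}
Section~\ref{par:criterion} contains a criterion for $\deg(f^n)\asymp\lambda(f)^n$, valid in all dimensions, and the proof of Theorem~B. Section~\ref{par:integral} constructs integral nef classes on rationally connected threefolds; it involves no dynamics. Theorem~A is proved in Section~\ref{par:proofA}.

\section{A criterion for purely exponential growth}\label{par:criterion}

In this section, $X$ is uniruled of dimension $d$, $f$ is dominant, and $\lambda=\lambda(f)$.

\subsection{Classes on all models}
A {\bf model} is a normal projective variety with a birational map to $X$. A {\bf class} is an element of the inductive limit of the spaces $N^1(U)_\R$, where $U$ runs over the smooth models. It is {\bf integral} if it comes from a divisor with integer coefficients on some $U$. Intersection products, and nef, big or pseudo-effective classes, are well defined. We write $A\leq B$ if $B-A$ is pseudo-effective. The map $f$ acts on classes by pull-back; this action preserves the above cones and is compatible with iteration. We set $H_n=(f^n)^*H$, so that $\deg(f^n)=H_n\cdot H^{d-1}$. If $A$ is nef and $B$ is big and nef, Siu's inequality \cite[Theorem~2.2.15]{Laz} reads
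\begin{equation}\label{eq:siu}
A\leq d\,\frac{A\cdot B^{d-1}}{B^d}\,B.
\end{equation}

Given $a\geq0$, we write $A\leq aK+B$ if $aK_U+B-A$ is pseudo-effective on a smooth model $U$ where $A$ and $B$ are defined. This condition does not depend on $U$, nor does the volume of $aK_U+B$, because relative canonical divisors of smooth models are effective and exceptional. Since ramification divisors are effective,
\[
A\leq aK+B\quad\Longrightarrow\quad f^*A\leq aK+f^*B.
\]

\subsection{Normalized classes}
A big and nef class $L$ is {\bf normalized} if $K+L$ is pseudo-effective but not big. As $X$ is uniruled, every big and nef class has a unique normalized multiple. To a normalized class we attach the adjoint expression
\[
P=K+2L.
\]
Let $a,b\geq0$ and $c=\max(a,b)$. From $cP-(aK+bL)=(c-a)(K+L)+(c+a-b)L$ we get
\begin{equation}\label{eq:dom}
A\leq aK+bL\quad\Longrightarrow\quad A\leq\max(a,b)P.
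\end{equation}
Consequently, if $f^*L\leq\rho L$ with $\rho\geq1$, then for all $c>0$ and $n\geq 0$
\begin{equation}\label{eq:iterate}
A\leq cP\quad\Longrightarrow\quad(f^n)^*A\leq2c\rho^nP.
\end{equation}

\begin{lem}\label{lem:lyap}
For every $\rho>\lambda$ there is a normalized class $L$, which is a positive combination of finitely many $H_k$, such that $f^*L\leq\rho L$.
\end{lem}

\begin{proof}
By \eqref{eq:siu}, $H_N\leq\rho^NH$ for some $N\geq1$. The class $L=\sum_{k=0}^{N-1}\rho^{-k}H_k$ satisfies $f^*L=\rho(L-H+\rho^{-N}H_N)\leq\rho L$. It remains to normalize it.
\end{proof}

\subsection{Rational curves and volumes}
The next lemma adapts the argument of Campana and Koll\'ar--Miyaoka--Mori that bounds the degree of Fano manifolds (see \cite[V.2]{Kol}).

\begin{lem}\label{lem:vol}
Assume that $f$ is primitive. If $L$ is normalized and $f^*L\leq\rho L$ with $\rho\geq 1$, then
\[
\vol(K+2L)\leq\left(8d(1+\rho)^{d-1}\right)^d.
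\]
\end{lem}

\begin{proof}
We work on a smooth model $U$ where $L$ is defined. Let $x$ be a very general point; all rational curves through $x$ are free. Denote by $Z_s(x)$ the closure of the union of the rational curves $C$ through $x$ with $L\cdot C\leq s$. These curves form a bounded family, since $L$ is big. The dimension $\delta(s)$ of $Z_s(x)$ does not depend on $x$.

The class $K_U+L/2$ is not pseudo-effective, so it is negative on the members $C'$ of a covering family of curves \cite{BDPP}. The theorem of Miyaoka and Mori \cite[II.5.8]{Kol} gives a rational curve $C$ through $x$ with
\[
L\cdot C\leq2d\,\frac{L\cdot C'}{-K_U\cdot C'}\leq4d.
\]
Thus $\delta(4d)\geq1$.

We claim that $\delta(s+\rho s)>\delta(s)$ whenever $0<\delta(s)<d$. Suppose not, and let $Z$ be a component of $Z_s(x)$ of dimension $\delta(s)$. It is also a component of $Z_{s+\rho s}(x)$. Let $y$ be a very general point of $Z$. Then $y$ is very general in $U$, because $Z$ contains $x$, and $y$ lies on no other component of $Z_{s+\rho s}(x)$. The union of a free curve from $x$ to $y$ and of a free curve through $y$ can be smoothed keeping $x$ fixed \cite[II.7.6]{Kol}. Hence $Z_{\rho s}(y)\subset Z_{s+\rho s}(x)$. All components of $Z_{\rho s}(y)$ contain $y$, so $Z_{\rho s}(y)\subset Z$ and, comparing dimensions,
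\[
Z_s(y)=Z_{\rho s}(y)=Z.
\]
It follows that $y\mapsto Z_s(y)$ defines a rational map from $U$ to its Chow variety, whose general fibers are the varieties $Z_s(y)$. A rational curve $C$ through $y$ moves in a covering family, so $L\cdot f(C)\leq f^*L\cdot C\leq\rho\,L\cdot C$. Therefore $f$ maps $Z_s(y)$ into $Z_{\rho s}(f(y))=Z_s(f(y))$. This contradicts primitivity, and proves the claim.

We obtain $Z_s(x)=U$ for $s=4d(1+\rho)^{d-1}$. The curves that sweep out $Z_s(x)$ satisfy $K_U\cdot C<0$, hence $(K_U+2L)\cdot C\leq2s$. Every effective $\R$-divisor in the class $K_U+2L$ thus has multiplicity at most $2s$ at $x$. Counting jets at $x$, we get $\vol(K_U+2L)\leq(2s)^d$.
\end{proof}

\subsection{The criterion}

\begin{pro}\label{pro:criterion}
Assume that $f$ is primitive. Suppose that there is a constant $c$ with the following property: for every $\rho\in\,]\lambda,2\lambda[$ there are a normalized class $L$ and an integral, big and nef class $G$ such that
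\[
f^*L\leq\rho L\quad\text{and}\quad G\leq c(K+2L).
\]
Then $\deg(f^n)\asymp\lambda^n$.
\end{pro}

\begin{proof}
By \cite{EKL}, the system $\vert K_U+2d^2G\vert$ defines a birational map, $U$ being a smooth model where $G$ is defined. Let $M$ be the class of its moving part, after resolution of the base locus. By \eqref{eq:dom}, $M\leq c'P$ with $c'=1+4d^2c$. By \eqref{eq:iterate}, the nef class $M+\rho^{-n}(f^n)^*M$ is at most $3c'P$. Lemma~\ref{lem:vol} now provides a constant $C$, independent of $\rho$ and $n$, such that
\begin{equation}\label{eq:bounds}
(f^n)^*M\cdot M^{d-1}\leq C\rho^n\quad\text{and}\quad(M+f^*M)^d\leq C.
\end{equation}

Take a sequence $(\rho_i)$ that decreases to $\lambda$. For each $i$, a general subsystem of $\vert M\vert$ maps $X$ birationally onto a hypersurface $X_i\subset\PP^{d+1}$, and conjugates $f$ to a map $f_i$ of $X_i$. Degrees being computed with ${\mathcal O}(1)$, we have $\deg(f_i^n)\leq C\rho_i^n$. By the second inequality in \eqref{eq:bounds}, the graphs $\Gamma_i\subset\PP^{d+1}\times\PP^{d+1}$ of the $f_i$ belong to a Chow variety of finite type.

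Choose a closed subset $S$ of this Chow variety which contains $\Gamma_i$ for infinitely many $i$, and is minimal for this property. We discard the other indices. Then $S$ is irreducible, and every non-empty open subset of $S$ contains $\Gamma_i$ for all large $i$. There is a non-empty open subset $S_0\subset S$ that parametrizes graphs of dominant self-maps $f_s$ of a flat family of irreducible hypersurfaces, the $f_s$ being the restrictions of a single rational self-map of the total space.

For each $n$, the function $s\mapsto\deg(f_s^n)$ takes a constant value $d_n$ on a dense open subset of $S_0$. Moreover $\deg(f_s^n)\leq d_n$ for every $s\in S_0$, because the graph of $f_s^n$ is a component of an effective limit of the general graphs (see also \cite{Xie24}). For fixed $n$ and all large $i$ we have $d_n=\deg(f_i^n)\leq C\rho_i^n$, whence $d_n\leq C\lambda^n$. Now fix one index $i$ with $\Gamma_i\in S_0$. Then $\deg(f_i^n)\leq C\lambda^n$ for all $n$, and $f_i$ is conjugate to $f$.
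\end{proof}

\subsection{Proof of Theorem~B}
Set $E=\sum E_i$ and fix $k$ such that $f^k$ ramifies along each $E_i$. Choose a pencil in $\vert q(K_Y+E)\vert$, for some $q\geq1$. It determines a non-constant rational function $\varphi$ and an integral nef class $G_0=\varphi^*{\mathcal O}_{\PP^1}(1)$. The pair $(Y,E)$ is canonical. Thus $G_0\leq q(K_U+E_U)$ on every smooth model $U$ above $Y$, where $E_U$ is the strict transform of $E$.

Let $L$ be given by Lemma~\ref{lem:lyap}, with $\rho<2\lambda$. Choose $U$ so that $f^k$ induces a morphism $g$ from $U$ to a smooth model $U'$ where $L$ is defined. The ramification divisor of $g$ contains $E_U$, and $g^*(K_{U'}+L)$ is pseudo-effective. Hence $E_U\leq K_U+\rho^kL$, and
\[
G_0\leq q(2K+(2\lambda)^kL).
\]
The functions $\varphi,\varphi\circ f,\dots,\varphi\circ f^{d-1}$ are algebraically independent: otherwise, the algebraic closure in $\C(X)$ of the field they generate would define an invariant fibration. So $G=\sum_{j=0}^{d-1}(f^j)^*G_0$ is big. By \eqref{eq:dom} and \eqref{eq:iterate}, $G\leq cP$ with $c$ independent of $\rho$, and Proposition~\ref{pro:criterion} applies.

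\section{Integral nef classes on threefolds}\label{par:integral}

In this section, $X$ is a rationally connected threefold. We use the terminology of \cite{KM}.

\subsection{Discrepancies and adjoint fibrations}
Let $V$ be a $\Q$-factorial model and $E$ be a prime divisor over $V$. We denote by $a_V(E)$ its log discrepancy. Let $L$ be a class, defined on a smooth model $g\colon U\to V$ that contains $E$. We set $L_V=g_*L$. The class $g^*L_V-L$ contains a unique $g$-exceptional divisor; the coefficient of $E$ in it is denoted by $\mult_V(L;E)$. This number is linear in $L$, and it is non-negative if $L$ is nef. By definition,
\begin{equation}\label{eq:discrep}
K_U+L\equiv g^*(K_V+L_V)+\sum_{E\subset U}\big(a_V(E)-1-\mult_V(L;E)\big)E.
\end{equation}

Say that $L$ is {\bf admissible} if it is normalized and is a positive combination of big and base point free divisors on a smooth model $U$. Using general members of large multiples of these divisors, we find a terminal pair $(U,B)$ with $B\equiv L$. By \cite{BCHM}, it has a $\Q$-factorial minimal model $(Y,B_Y)$ and there is a fibration
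\[
\pi\colon Y\to Z
\]
such that $K_Y+B_Y$ is $\R$-linearly equivalent to the pull-back of an ample $\R$-divisor. No component of $B$ is contracted, so $(Y,B_Y)$ is terminal. The map $X\dashrightarrow Z$ depends only on $L$; we call it the {\bf adjoint fibration} of $L$. Since $K+L$ is not big, $\dim Z\leq2$.

\begin{pro}\label{pro:integral}
There is a constant $c$ with the following property. If $L$ is an admissible class whose adjoint fibration has a base of dimension at most $1$, there is a non-zero integral nef class $G$ such that $G\leq c(K+2L)$.
\end{pro}

\subsection{Three results from birational geometry}
Besides \cite{BCHM}, the proof relies on the following statements.

\begin{itemize}
\item[(a)] (Birkar, \cite[Theorems~1.3 and~1.4]{Bir24}) Consider the projective $\frac12$-lc threefold pairs $(Y,B)$ with a fibration onto $\PP^1$, with general fiber $F$, such that $-K_Y$ is relatively big and $K_Y+B\sim_\R\beta F$ for some $\beta<1$. Then the pairs $(Y,\Delta)$, where $0\leq\Delta\leq B$ has non-zero coefficients $\geq\frac12$, form a log bounded family; and $(Y,(1+t)B)$ is klt for a uniform $t>0$. The same holds when the base is a point and $F=0$.

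\item[(b)] (Kawamata, \cite{Kaw}) Over a terminal threefold point of index $r>1$, there is an exceptional divisor with discrepancy $1/r$.

\item[(c)] (Lazi\'c, Matsumura, Peternell, Tsakanikas and Xie, \cite[Theorem~A]{LMPTX}) If $V$ is a $\Q$-factorial klt projective threefold and $-K_V$ is nef, then $-K_V$ is numerically equivalent to an effective divisor.
\end{itemize}

\subsection{Negative curves on surfaces}
Nefness is not a constructible condition in families. We shall get around this problem with the following lemma.

\begin{lem}\label{lem:surface}
Let $T$ be a smooth projective surface and $A$ be an ample divisor on $T$. Let $D$ be a divisor with $D^2=0$, $K_T\cdot D\leq0$ and $h=D\cdot A\geq0$. Every irreducible curve $C$ with $D\cdot C<0$ satisfies
\[
A\cdot C\leq h\,(1+\gamma^2/8),\quad\text{where}\quad\gamma^2=\frac{(K_T\cdot A)^2}{A^2}-K_T^2.
\]
\end{lem}

\begin{proof}
If $h=0$, the Hodge index theorem gives $D\equiv0$ and there is no such curve. Assume $h>0$. Set $x=(A\cdot C)/h$ and $u=C-xD$. Then $u\cdot A=0$. The form is negative definite on $A^\perp$, so $u^2=-y^2$ for some $y\geq0$, and $K_T\cdot u\leq\gamma y$. Since $D\cdot C\leq-1$, the adjunction formula gives
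\[
y^2+2x\leq-C^2\leq2+K_T\cdot C\leq2+K_T\cdot u\leq2+\gamma y.
\]
Hence $2x\leq2+\gamma^2/4$.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:integral}}
Suppose that for each integer $m\geq3$ there is a class $L_m$ as in the statement, such that no non-zero integral nef class satisfies $G\leq m(K+2L_m)$.

\smallskip

\noindent{\bf Step 1.-- Bounded models.} Let $(Y_m,B_m)$ be the minimal model attached to $L_m$. Write $K_{Y_m}+B_m\sim_\R\beta_mF_m$, where $F_m$ is a general fiber of the adjoint fibration if its base is $\PP^1$, and $F_m=0$, $\beta_m=0$ otherwise. Since $\beta_mF_m\leq K+L_m$, our assumption implies $\beta_m<1/m$. For every prime divisor $E$ over $Y_m$, set
\[
\alpha_m(E)=a_{Y_m}(E)-1-\mult_{Y_m}(L_m;E).
\]
This number is non-negative because $(Y_m,B_m)$ is terminal. On all sufficiently high smooth models,
\begin{equation}\label{eq:alpha}
K_U+L_m\equiv\beta_mF_m+\sum_{E\subset U}\alpha_m(E)E.
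\end{equation}
Apply (a) to $(Y_m,B_m+F_m/2)$ and to $(Y_m,B_m)$. The couples $(Y_m,F_m)$ form a bounded family, and there is $\delta>0$ such that
\begin{equation}\label{eq:margin}
1+\alpha_m(E)\geq\delta\,a_{Y_m}(E)
\end{equation}
for all $m$ and $E$. The Cartier indices of the $K_{Y_m}$ are bounded too \cite[Lemma~2.24]{Bir19}.

\smallskip

\noindent{\bf Step 2.-- The limit variety.} Fix a non-principal ultrafilter on the integers; limits in $m$ and the words ``almost all $m$'' refer to it. The corresponding ultrapower $\kk$ of $\C$ is a field isomorphic to $\C$. A sequence of projective varieties, divisors or rational maps defined by equations of bounded degree determines such an object over $\kk$. Conversely, each object $V$ over $\kk$ comes from a bounded sequence $(V_m)$. A constructible property holds for $V$ if and only if it holds for almost all $V_m$. This applies to smoothness, normal crossings, ampleness, and the values of intersection numbers and discrepancies. When no confusion is possible, we use the same letter for a divisor over $\kk$ and for its specializations.

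In this way $(Y_m,F_m)$ determines a terminal threefold $Y$ over $\kk$, with $H^1(Y,{\mathcal O}_Y)=0$, and a divisor $F$. A small $\Q$-factorialization of $Y$ specializes to small projective morphisms onto the $Y_m$; these are isomorphisms, so $Y$ is $\Q$-factorial. For a prime divisor $E$ over $Y$ we set
\[
\alpha(E)=\lim_m\alpha_m(E).
\]
Then $\alpha(E)\geq0$ and $1+\alpha(E)\geq\delta a_Y(E)$.

Let $V$ be a $\Q$-factorial model of $Y$. By \eqref{eq:alpha},
\begin{equation}\label{eq:Nm}
K_{V_m}+(L_m)_{V_m}\sim_\R N_m:=\beta_mF_V+\sum_{E\subset V}\alpha_m(E)E.
\end{equation}
The divisor $N_m$ is effective, and it is a combination of a fixed finite set of $\Q$-Cartier divisors defined over $\kk$. In particular $(L_m)_{V_m}$ is $\R$-Cartier, and we can define
\[
\mu_V(E)=\lim_m\mult_{V_m}(L_m;E).
\]

\smallskip

\noindent{\bf Step 3.-- Approximation.} The base loci of the $L_m$ need not be bounded. We approximate them by multiplier ideals, in the manner of Demailly (see \cite[Chapter~9]{Laz} for the properties used below).

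Fix a log resolution $W\to Y$, with exceptional divisors $E_i$. Fix a very ample divisor $\Theta$ on $W$ such that $\Theta-tF-\sum t_iE_i$ is ample for all $t,t_i\in[0,1]$. Write $L_m=\sum w_kD_k$ with $D_k$ base point free, and let ${\mathfrak b}_k$ be the base ideal of the image of $\vert D_k\vert$ on $W_m$. Given an integer $p\geq1$, consider the multiplier ideal ${\mathfrak a}={\mathcal J}(\prod_k{\mathfrak b}_k^{pw_k})$. For every prime divisor $E$ over $W_m$,
\[
p\,\mult_{W_m}(L_m;E)-a_{W_m}(E)\leq\ord_E({\mathfrak a})\leq p\,\mult_{W_m}(L_m;E).
\]
The first inequality comes from the definition of ${\mathfrak a}$, and the second from subadditivity. Set
\[
R=-pK_W+\lfloor p\beta_m\rfloor F+\sum_i\lfloor p\alpha_m(E_i)\rfloor E_i+\Theta.
\]
By \eqref{eq:alpha}, $R-p(L_m)_{W_m}$ is ample. Nadel vanishing and Castelnuovo--Mumford regularity show that ${\mathcal O}(K_W+R+3\Theta)\otimes{\mathfrak a}$ is globally generated. Let $M_{p,m}$ be $1/p$ times the moving class of this linear system. For fixed $p$ these systems have bounded degree, so they determine a linear system over $\kk$ and a nef class $M_p$. We have
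\begin{equation}\label{eq:diff}
M_{p,m}-L_m\equiv\frac1p\Big(K_W+4\Theta-tF-\sum_it_iE_i\Big)+\sum_E\epsilon_EE,
\end{equation}
with $t,t_i\in[0,1]$ and $0\leq\epsilon_E\leq a_{W_m}(E)/p$; the last sum involves only divisors which are exceptional over $W_m$.

Let $V$ be a $\Q$-factorial terminal model of $Y$. The push-forward of \eqref{eq:diff} to $V_m$ is a combination of finitely many fixed divisors, with coefficients $O(1/p)$. Take a common log resolution of $V$, $W$, and all the fixed divisors involved. On it one sees that the orders of these divisors along $E$ are $O(a_{V_m}(E))$, and that $a_{V_m}(E)$, $a_{W_m}(E)$ and $a_{Y_m}(E)$ are comparable, uniformly in $E$ and $m$. Thus there is a constant $C_V$ such that
\begin{equation}\label{eq:approx}
\vert\mult_{V_m}(M_{p,m};E)-\mult_{V_m}(L_m;E)\vert\leq\frac{C_V}{p}\,a_{V_m}(E)
\end{equation}
for almost all $m$, all $p$, and {\sl all} prime divisors $E$ over $V_m$. In the limit,
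\begin{equation}\label{eq:approxlim}
\vert\mult_V(M_p;E)-\mu_V(E)\vert\leq\frac{C_V}{p}\,a_V(E).
\end{equation}

\smallskip

\noindent{\bf Step 4.-- Crepant models.} We first prove the following assertion.

\smallskip

$(\star)$ {\sl For every $\eta>0$, only finitely many exceptional divisors $E$ over $Y$ satisfy $\alpha(E)<1-\eta$.}

\smallskip

We may assume $\eta<1$. Set $\alpha'(E)=a_Y(E)-1-\mult_Y(M_p;E)$ and $\epsilon=\eta/4$. By \eqref{eq:margin} and \eqref{eq:approxlim}, $\vert\alpha'-\alpha\vert\leq\epsilon(1+\alpha)$ if $p$ is large; hence $\alpha'\geq-\epsilon$. On a log resolution of $Y$ and of the system defining $M_p$, the function $\alpha'$ is the discrepancy of a normal crossing divisor with coefficients $\leq\epsilon$. A divisor which is exceptional over this resolution therefore satisfies $\alpha'\geq1-2\epsilon$ \cite[Corollary~2.31]{KM}, whence $\alpha\geq1-4\epsilon$. This proves $(\star)$. In particular, the non-zero values of $\alpha$ are bounded from below by some $\alpha_0>0$.

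Say that a $\Q$-factorial model $V$ of $Y$ is {\bf crepant} if its prime divisors are exactly the $E$ with $\alpha(E)=0$. For such a model the coefficients of $N_m$ go to $0$. Comparing \eqref{eq:discrep} and \eqref{eq:alpha} on a resolution of $V$, we get
\begin{equation}\label{eq:crepant}
\alpha(E)=a_V(E)-1-\mu_V(E)
\end{equation}
for all $E$. Thus $a_V(E)-1\geq\alpha(E)\geq\alpha_0$ if $E$ is exceptional over $V$, and $V$ is terminal. By (b), there is an integer $r$ such that $rK_V$ is Cartier on every crepant model. By \eqref{eq:Nm} and \eqref{eq:diff}, $(M_p)_V$ converges to $-K_V$ in $N^1(V)_\R$. Finally, \eqref{eq:margin}, \eqref{eq:approxlim} and \eqref{eq:crepant} give $t>1$ such that $(V,tM_p)$ is klt for all large $p$; here $M_p$ stands for a general $\Q$-divisor in this class, coming from a multiple of its linear system.

Crepant models exist. Indeed, the pair $(Y,tM_p)$ is klt for the same reason. The exceptional divisors over $Y$ with $\alpha=0$ are finite in number, and they satisfy $\mu_Y=a_Y-1>0$. For large $p$, their log discrepancies with respect to $(Y,tM_p)$ are less than $1$. So there is a $\Q$-factorial model that extracts exactly these divisors \cite[Corollary~1.4.3]{BCHM}.

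\smallskip

\noindent{\bf Step 5.-- A crepant model with nef anticanonical class.} Let $V^0$ be a crepant model, $D=-K_{V^0}$, and $A$ be an ample divisor on $V^0$. For each $\epsilon>0$,
\[
(t-1)(D+\epsilon A)=K_{V^0}+t(M_p)_{V^0}+\big[(t-1)\epsilon A+t(D-(M_p)_{V^0})\big],
\]
and the bracket is ample for large $p$. So $D+\epsilon A$ is proportional to the adjoint class of a klt pair with big boundary, and we can run the $D$-minimal model program with scaling of $A$ \cite{BCHM}: each of its steps is a step of the program for $D+\epsilon A$ when $\epsilon$ is small. As $D$ is a limit of movable classes, every step $V^i\dashrightarrow V^{i+1}$ is a $D$-flip, i.e.\ the inverse of a flip for the canonical class. All the $V^i$ are crepant.

We prove termination by a count in the style of Shokurov's difficulty. Being terminal, $V^i$ is smooth at the generic point of a curve in the flipping locus. Blowing up this curve gives a divisor $E^i$ with $a_{V^i}(E^i)=2$. Log discrepancies do not increase under a $D$-flip, and they decrease over the flipping locus \cite[Lemma~3.38]{KM}. Therefore $a_{V^j}(E^i)\leq2-1/r$ for all $j>i$. This shows that the $E^i$ are pairwise distinct, and that $0<\alpha(E^i)\leq1-1/r$. By $(\star)$ the program stops. We obtain a crepant model $V$ on which $D=-K_V$ is nef.

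\smallskip

\noindent{\bf Step 6.-- Comparison of $D$ and $L_m$.} If $E$ is exceptional over $V$, then $\alpha(E)\geq\alpha_0$, and $1+\alpha(E)$ is at least a fixed positive multiple of $a_V(E)$. So there is $\theta\in\,]0,1/4]$ such that $\alpha(E)\geq3\theta a_V(E)$ for all these divisors. Fix $p\geq C_V/\theta$. By \eqref{eq:approxlim} and \eqref{eq:crepant},
\begin{equation}\label{eq:terminal}
\mult_V(M_p;E)\leq(1-2\theta)a_V(E)-1
\end{equation}
for every exceptional divisor $E$ over $V$.

This property can be tested on the finitely many exceptional divisors of a log resolution $V'$ of $V$ and $M_p$. Indeed, if it holds for them and if $E$ is exceptional over $V'$, then
\[
\mult_V(M_p;E)\leq(1-2\theta)\big(a_V(E)-a_{V'}(E)\big),
\]
and $(1-2\theta)a_{V'}(E)\geq1$. Hence \eqref{eq:terminal} holds for $M_{p,m}$ on $V_m$, for almost all $m$. With \eqref{eq:approx}, this gives
\[
\mult_{V_m}(L_m;E)\leq(1-\theta)a_{V_m}(E)-1
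\]
for all exceptional divisors over $V_m$. Set $\tau=1/(1-\theta)$. In Equation~\eqref{eq:discrep}, applied to $\tau L_m$ and $V_m$, all coefficients of the sum are non-negative. Since $K_{V_m}+\tau(L_m)_{V_m}\equiv(\tau-1)D+\tau N_m$, we obtain
\begin{equation}\label{eq:Ddom}
(\tau-1)D\leq K+\tau L_m\leq K+2L_m
\end{equation}
for almost all $m$, where $D$ now denotes the class determined by $-K_{V_m}$.

\smallskip

\noindent{\bf Step 7.-- Conclusion.} If $D$ is big on $V$, some multiple $qD$ moves in a pencil. This pencil specializes to $V_m$, and its moving part is a non-zero integral nef class $G\leq qD$. By \eqref{eq:Ddom}, this contradicts the choice of $L_m$ for large $m$.

So $D^3=0$. By (c), $D\sim_\R\sum b_jS_j$ for some prime divisors $S_j$ and some $b_j>0$. As $D$ is nef, $D^2\cdot S_j=0$ for all $j$, and then $S_j^2\cdot D\leq0$. Let $T$ be a resolution of $S_j$. The singularities of $V$ are isolated, so adjunction gives
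\[
K_T\cdot D_{\vert T}\leq(K_V+S_j)\cdot S_j\cdot D=S_j^2\cdot D\leq0.
\]
Thus Lemma~\ref{lem:surface} applies to the pull-back of $rD$ to $T_m$, with a bound that does not depend on $m$. If $T_m$ contained a $D$-negative curve for almost all $m$, these curves would have bounded degree and would define a $D$-negative curve on $T$. There is no such curve. Since a $D$-negative curve on $V_m$ must lie on one of the $S_j$, we conclude that $D$ is nef on $V_m$ for almost all $m$.

The class $G=rD$ is then integral and nef. It is not zero, because $V_m$ is terminal and uniruled. Again, \eqref{eq:Ddom} contradicts the choice of $L_m$. This proves Proposition~\ref{pro:integral}.

\section{Resonant transformations}\label{par:proofA}

Let $f$ be a birational transformation of a smooth projective threefold $X$, with $\lambda=\lambda(f)>1$. In view of Theorem~\ref{thm:DF}, we assume in this section that
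\[
\lambda_2(f)=\lambda^2.
\]
The classes $H_n$ are now defined for all $n\in\Z$, and $f^*$ preserves intersection numbers. By the product formula of Dinh and Nguy\^en \cite{DN}, a birational transformation of a threefold that preserves a fibration over a curve or a surface satisfies $\lambda_1=\lambda_2$. Hence {\sl $f$ is primitive}.

\subsection{From nef classes to big classes}

\begin{lem}\label{lem:big}
If $G$ is a non-zero integral nef class, then $G+f^*G+(f^2)^*G$ is big.
\end{lem}

\begin{proof}
We start with a special case of Xie's recursive inequalities \cite{Xie24}. Set $S=\lambda^nH_n+H_{-n}$, with $n\geq1$. We have
\[
S^3\geq3\lambda^{2n}\deg_2(f^{2n})=\lambda^{6n+o(n)}.
\]
By \eqref{eq:siu}, $H\cdot H_n\cdot H_{-n}=O(\deg_1(f^n)\deg_2(f^n))$, so that
\[
H\cdot S^2=\lambda^{2n}\deg_2(f^n)+2\lambda^nH\cdot H_n\cdot H_{-n}+\deg_1(f^n)\leq\lambda^{4n+o(n)}.
\]
A second application of \eqref{eq:siu} gives
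\begin{equation}\label{eq:xie}
H\leq\lambda^{-n+o(n)}H_n+\lambda^{-2n+o(n)}H_{-n}.
\end{equation}

Suppose that the lemma is false. The numerical dimensions of $G$, $G+f^*G$ and $G+f^*G+(f^2)^*G$ form a non-decreasing sequence in $\{1,2\}$. So for $A=G$ or $A=G+f^*G$, the three classes $A$, $A'=f^*A$ and $A+A'$ have the same numerical dimension $\nu\in\{1,2\}$.

We claim that $(A')^\nu\equiv eA^\nu$ for some $e>0$. For a nef class $N$, the form $(x,y)\mapsto x\cdot y\cdot N$ has at most one positive eigenvalue. Two isotropic and orthogonal vectors are therefore dependent modulo its kernel. If $\nu=1$, take for $N$ an ample class on a model where $A$ and $A'$ are defined; the kernel is trivial and the claim follows. If $\nu=2$, take $N=A$, and then $N=A'$: the class $A\cdot A'$ is a multiple of both $A^2$ and $(A')^2$. It is not zero, because $(A\cdot A'\cdot H)^2\geq(A^2\cdot H)((A')^2\cdot H)>0$. This proves the claim.

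The numbers $((f^n)^*A)^\nu\cdot H^{3-\nu}=e^nA^\nu\cdot H^{3-\nu}$ are positive integers for all $n\in\Z$. Hence $e=1$.

If $\nu=2$, the positive number $A^2\cdot H_n$ does not depend on $n\in\Z$, and this contradicts \eqref{eq:xie}. If $\nu=1$, set $u_n=A\cdot H\cdot H_n$. Then $u_n=u_{-n}>0$ and $u_n\leq\lambda^{n+o(n)}$ as $n$ goes to $+\infty$. Intersecting \eqref{eq:xie} with $A\cdot H$, we get $u_n\geq\lambda^{n+o(n)}$. Intersecting it with $A\cdot H_n$, we get
\[
u_n\leq\lambda^{-n+o(n)}u_0+\lambda^{-2n+o(n)}u_{2n}\leq\lambda^{o(n)}.
\]
These two estimates are incompatible.
\end{proof}

\subsection{Avoiding conic bundles}
To apply Proposition~\ref{pro:integral}, we move the adjoint class along the boundary of the pseudo-effective cone, as in Hacon and McKernan's approach to the Sarkisov program \cite{HM}.

\begin{lem}\label{lem:wall}
Assume that $X$ is rationally connected. For every $\rho>\lambda$ there is an admissible class $L$, with $f^*L\leq\rho L$, whose adjoint fibration has a base of dimension at most $1$.
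\end{lem}

\begin{proof}
Let $L_0$ be given by Lemma~\ref{lem:lyap}. For $s\in[0,1]$, let $L_s$ be the normalized multiple of $(1-s)L_0+sf^*L_0$. These classes are admissible, satisfy $f^*L_s\leq\rho L_s$, are defined on one smooth model $U$, and depend continuously on $s$. Suppose that each adjoint fibration $\pi_s$ has a base of dimension $2$, and denote by $C_s\subset U$ a general fiber of $\pi_s$.

On the minimal model attached to $L_s$, a general fiber avoids any given subset of codimension $2$. It lies therefore in the locus where this model is isomorphic to $U$, and $(K_U+L_s)\cdot C_s=0$. Conversely, if $(K_U+L_{s'})\cdot C_s=0$, then $\pi_{s'}$ contracts $C_s$, because $K+L_{s'}$ dominates the pull-back of an ample class by $\pi_{s'}$. Thus
\[
I_s=\{s'\in[0,1]\;\vert\;(K_U+L_{s'})\cdot C_s=0\}
\]
is the set of parameters for which $\pi_{s'}$ and $\pi_s$ have the same general fibers. The sets $I_s$ are closed and form a partition of $[0,1]$. This partition is countable, since $I_s$ depends only on the numerical class of the curve $C_s$. By Sierpi\'nski's theorem, an interval has no non-trivial countable partition into closed sets. So $\pi_0$ and $\pi_1$ have the same fibers. But $L_1=f^*L_0$ and $\pi_1=\pi_0\circ f$, because $f$ is birational. This contradicts the primitivity of $f$.
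\end{proof}

\subsection{Proof of Theorem~A}
The maximal rationally connected fibration of $X$ is invariant under $f$. Since $f$ is primitive, $X$ is either rationally connected or not uniruled.

Assume that $X$ is rationally connected, and let $\rho\in\,]\lambda,2\lambda[$. Take $L$ as in Lemma~\ref{lem:wall}. Proposition~\ref{pro:integral} provides a non-zero integral nef class $G\leq c(K+2L)$, with $c$ independent of $\rho$. By Lemma~\ref{lem:big} and \eqref{eq:iterate}, the integral nef class $G+f^*G+(f^2)^*G$ is big and is at most $c(1+4\lambda+8\lambda^2)(K+2L)$. Proposition~\ref{pro:criterion} gives $\deg(f^n)\asymp\lambda^n$.

Assume that $X$ is not uniruled. It has a $\Q$-factorial terminal minimal model $X'$, on which $f$ is an isomorphism in codimension $1$ \cite[Corollary~3.54]{KM}. The action $\Phi$ of $f$ on $N^1(X')_\R$ is then compatible with iteration, and it preserves the pseudo-effective cone. An ample class $A$ lies in the interior of this cone, and $A^2$ is positive on its non-zero elements. Hence
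\[
\deg(f^n)\asymp\Phi^n(A)\cdot A^2\asymp\Vert\Phi^n\Vert,
\]
and the Jordan form of $\Phi$ gives $\deg(f^n)\asymp n^\ell\lambda^n$ for an integer $\ell\geq0$. This concludes the proof.

\end{document}
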